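\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremknown}{Theorem}
\newtheorem*{conjectureknown}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ini}{in}
\newcommand{\MNA}{\mathrm{M}^{\mathrm{NA}}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Antiflips and K-stable limits]{Antiflips and unbounded K-stable limits of polarized surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the blow-up of a del Pezzo surface $\Sigma$ of degree one at a point, with exceptional curve $E$, polarized by $-rK_\Sigma-E$ for a fixed rational number $r>1$. We show that the members of this family with a constant scalar curvature K\"ahler (cscK) metric have K-stable limits with Wahl singularities of arbitrarily large index. Each of these limits is a cscK orbifold with finite automorphism group. So the K-stable limits of one irreducible family of polarized manifolds need not be bounded, and the boundedness predicted by the K-moduli conjecture fails already in dimension two. The limits come from the Mori sequences of divisorial contractions and of antiflips over the singularity $\frac14(1,1)$. As an application, the inequality which defines the controlled cone, where cscK surfaces are known not to collapse, cannot be relaxed by any positive constant.
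\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A \emph{polarized variety} $(X,L)$ is a normal complex projective variety with an ample $\mathbb{Q}$-Cartier $\mathbb{Q}$-divisor. It is a \emph{limit} of a family of polarized manifolds if there is a flat projective family $\mathcal{X}\to\mathbb{D}$ over a disk, with $K_{\mathcal{X}}$ $\mathbb{Q}$-Cartier and with a relatively ample $\mathbb{Q}$-line bundle, whose central fiber is $(X,L)$ and whose other fibers belong to the given family. A set of varieties is \emph{bounded} if all of them occur as fibers of one morphism of finite type.

The K-moduli conjecture of Odaka~\cite[Conjecture~3.1]{Odaka} predicts that K-polystable polarized varieties, in particular those with a constant scalar curvature K\"ahler (cscK) metric, form a moduli space whose connected components are projective; see also Hashizume--Hattori~\cite[Conjecture~1.1]{HH}. A moduli space of this kind, with a stack of finite type above each component, requires the following statement.

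\begin{conjectureknown}[Boundedness in the K-moduli conjecture]
The K-polystable limits of an irreducible family of K-polystable polarized manifolds form a bounded set.
\end{conjectureknown}

For canonically polarized surfaces this is due to Alexeev~\cite{Alexeev}, and for anticanonically polarized Fano manifolds to Donaldson--Sun~\cite{DS} and Jiang~\cite{Jiang}. For other polarizations of surfaces, Chen--LeBrun--Weber~\cite{CLW}, following an idea of Tian, bound the Sobolev constant of a cscK metric in $c_1(L)$ when $L$ lies in the \emph{controlled cone}
\begin{equation}\label{equation:controlled}
c_1\cdot L>0,\qquad c_1^2-\frac23\,\frac{(c_1\cdot L)^2}{L^2}>0.
\end{equation}
Recently Zhang--Zhou~\cite{ZZ} study the limits of non-collapsed polarized cscK surfaces, and they ask for a projective moduli space in the controlled cone \cite[Problem~8.5]{ZZ}.

It is known that K-\emph{semi}stable limits can be unbounded. A polarized elliptic curve degenerates to cycles of rational curves of any length, and the log Calabi--Yau pairs of ABBDILW~\cite{ABB} are unbounded too. But these examples are strictly semistable, and one expects a moduli space to identify them or to discard them. For instance, Alper--Halpern-Leistner~\cite[Question~6.10]{AHL} ask whether a refinement of K-semistability is bounded.

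A different source of unboundedness appears in Park--Shin--Urz\'ua~\cite{PSU}. Let $B_{m,1}$ be the Milnor fiber of the Wahl singularity $\frac{1}{m^2}(1,m-1)$, and let $V_{-4}$ be a neighborhood of a $(-4)$-sphere. The following is their extension of results of Khodorovskiy.

\begin{theoremknown}[{PSU~\cite[Section~4]{PSU}}]
The disjoint union $B_{m,1}\sqcup B_{m+2,1}$ embeds smoothly in $V_{-4}$ for odd $m\ge3$, and in $B_{2,1}\sharp\overline{\mathbb{CP}^2}$ for even $m\ge2$.
\end{theoremknown}

The reason is that the members of a Mori sequence, in the sense of Mori~\cite{Mori} and HTU~\cite{HTU}, are infinitely many different degenerations with the same general fiber. The canonical class is negative on their exceptional curves, so they never appear among canonically polarized limits. In this paper we show that, for other polarizations, they can be K-stable all at once.

\begin{theorem}[Proposition~\ref{proposition:smoothing}, Theorems~\ref{theorem:metrics} and~\ref{theorem:K-stable}]\label{maintheorem}
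Fix a rational number $r>1$. For every sufficiently large integer $m$ there is a polarized surface $(X_m,L_m)$ with the following properties.
\begin{enumerate}
\item Its singularities are $\frac{1}{m^2}(1,m-1)$, $\frac{1}{(m+2)^2}(1,m+1)$, one $A_3$ and four $A_1$.
\item It is K-stable, it has no nonzero holomorphic vector fields, and $c_1(L_m)$ contains an orbifold cscK metric.
\item It has a polarized $\mathbb{Q}$-Gorenstein smoothing whose fibers over small $t>0$ have cscK metrics.
\item The polarized deformation class of these fibers depends only on $r$ and on the parity of $m$. For even $m$ they are of the form
\begin{equation*}
(\mathrm{Bl}_p\Sigma,\ -rK_\Sigma-E),
\end{equation*}
where $\Sigma$ is a smooth del Pezzo surface of degree one and $E$ is the exceptional curve over $p\in\Sigma$.
\end{enumerate}
\end{theorem}

The range of $r$ is optimal, because $-rK_\Sigma-E$ is not ample for $r\le1$. For integers $r$ and even $m$, the divisor $L_m$ is integral and even its Hilbert function does not depend on $m$ (Proposition~\ref{proposition:Hilbert}).

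\begin{corollary}[cf.~Section~\ref{section:unbounded}]\label{maincorollary-unbounded}
The boundedness conjecture above is false for surfaces. For every rational $r>1$, the K-stable limits of the cscK surfaces $(\mathrm{Bl}_p\Sigma,-rK_\Sigma-E)$ are unbounded. An algebraic stack, locally of finite type, which parametrizes all these limits has no good moduli space of finite type.
\end{corollary}

The surfaces $X_m$ are normal and K-stable. Hence boundedness cannot be restored by passing to S-equivalence, nor by any refinement of K-semistability which keeps the K-stable varieties. There is also a metric consequence.

\begin{corollary}[cf.~Section~\ref{section:unbounded}]\label{maincorollary-collapse}
For every rational $r>1$, the cscK surfaces $(\mathrm{Bl}_p\Sigma,-rK_\Sigma-E)$ contain balls of radius $\rho<1$ with arbitrarily small ratio $\Vol/\rho^4$. In particular their Sobolev constants are unbounded. These surfaces satisfy
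\begin{equation*}
c_1\cdot L>0,\qquad c_1^2-\frac23\,\frac{(c_1\cdot L)^2}{L^2}=-\frac23\cdot\frac{r-1}{r+1},
\end{equation*}
so the second inequality in \eqref{equation:controlled} cannot be weakened to ``$>-\varepsilon$'' for any $\varepsilon>0$.
\end{corollary}

The surface $X_m$ is the quotient of a toric surface by an involution, and the Mori sequence cuts two corners of a square in infinitely many ways. This picture of Mori sequences by polygons is due to Evans--Urz\'ua~\cite{EU}, who use it for symplectic embeddings. For a single $m$ and large $r$, one expects a cscK metric from gluing methods. The difficulty is to keep $r$ fixed while the orbifold groups grow. We do this by proving Donaldson's toric stability inequality for all large $m$ at once. The metrics then come from Donaldson~\cite{Don09} and Biquard--Rollin~\cite{BR}. For K-stability we degenerate filtrations to torus invariant ones, an idea of Codogni--Stoppa~\cite{CS}, and we add an argument for the case of equality.

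The paper is organized as follows. Section~\ref{section:preliminaries} collects the results which we quote. In Section~\ref{section:antiflips} we construct the surfaces and identify their smoothings by means of the minimal model program. The metrics are obtained in Section~\ref{section:metrics}, and K-stability is proved in Section~\ref{section:stability}. We deduce the two corollaries in Section~\ref{section:unbounded}.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Two Mori sequences}

We write $[b_1,\dotsc,b_s]$ for a Hirzebruch--Jung continued fraction and for the corresponding chain of rational curves. The Wahl singularity $\frac{1}{n^2}(1,n-1)$ has the chain $[n+2,2,\dotsc,2]$ of length $n-1$. For $m\ge2$, the chain
\begin{equation}\label{equation:chain}
[m+4,\underbrace{2,\dotsc,2}_{m}]-1-[m+2,\underbrace{2,\dotsc,2}_{m-2}]
\end{equation}
blows down to $[4]$. Contracting the two bracketed chains gives an extremal neighborhood of type mk2A over $\frac14(1,1)$. The even values of $m$ form one Mori sequence, and the odd values form another.

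\begin{proposition}[{HTU~\cite[Section~3]{HTU}; see PSU~\cite[Sections~2.3 and~4]{PSU}}]\label{proposition:Mori}
Let $\pi\colon X\to Y$ be a birational morphism of normal projective surfaces which contracts only one curve $C$, to a point $Q$ of type $\frac14(1,1)$. Assume that the minimal resolution of $X$ along $C$ is \eqref{equation:chain}, the $(-1)$-curve being $C$. Let $\mathcal{X}\to\mathbb{D}$ be a $\mathbb{Q}$-Gorenstein smoothing of $X$, and let $\Phi\colon\mathcal{X}\to\mathcal{Y}$ be its blow-down to a deformation of $Y$.
\begin{enumerate}
\item If $m$ is even, then $\Phi$ is a divisorial contraction, $\mathcal{Y}$ is a $\mathbb{Q}$-Gorenstein smoothing of $Y$, and $\Phi$ contracts one $(-1)$-curve in each smooth fiber.
\item If $m$ is odd, then $\Phi$ is a flipping contraction, and the central fiber of its flip $\mathcal{X}^+\to\mathcal{Y}$ is the minimal resolution of $Y$ at $Q$.
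\end{enumerate}
\end{proposition}

\subsection{K-stability}
\label{subsection:K-stability}

All facts in this subsection are in BHJ~\cite[Sections~2, 3, 5, 7]{BHJ}. After replacing $L$ by a multiple, an ample test configuration of $(X,L)$ gives a decreasing, multiplicative, finitely generated $\mathbb{Z}$-filtration $F^\lambda R_k$ of the spaces $R_k=H^0(X,kL)$. Its jumping numbers on $R_k$ are $O(k)$. Let $w(k)$ be their sum. The \emph{Donaldson--Futaki invariant} is $\DF=-2F_1$, where
\begin{equation*}
\frac{w(k)}{k\dim R_k}=F_0+\frac{F_1}{k}+O(k^{-2}).
\end{equation*}
The distribution of the jumping numbers divided by $k$ converges to the \emph{Duistermaat--Heckman measure}. A normal ample test configuration is trivial if and only if this measure is a Dirac mass. We call $(X,L)$ \emph{K-stable} if $\DF>0$ for all nontrivial normal ample test configurations.

For a normal test configuration $(\mathcal{T},\mathcal{L})$ of a surface, compactified over $\mathbb{P}^1$, put
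\begin{equation}\label{equation:Mabuchi}
\MNA=\frac{(K_{\mathcal{T}/\mathbb{P}^1}+\mathcal{T}_{0,\mathrm{red}}-\mathcal{T}_0)\cdot\mathcal{L}^2}{L^2}-\frac{2K_X\cdot L}{3L^2}\cdot\frac{\mathcal{L}^3}{L^2}.
\end{equation}
Then $\DF\ge\MNA$, with equality if $\mathcal{T}_0$ is reduced. A normalized base change of degree $d$ multiplies $\MNA$ by $d$, rescales the Duistermaat--Heckman measure by $d$, and has reduced central fiber if $d$ is sufficiently divisible.

\subsection{Toric surfaces and cscK metrics}

Let $M$ be a lattice of rank two with dual lattice $N$, and let $P\subset M_{\mathbb{R}}$ be a rational polygon. Let $\mu$ be a Lebesgue measure. On an edge with primitive normal $\nu\in N$, define a measure $\sigma$ by $d\sigma\wedge d\nu=\pm d\mu$. For a continuous function $f$ on $P$, put
\begin{equation*}
\cD_P(f)=\int_{\partial P}f\,d\sigma-a\int_Pf\,d\mu,\qquad a=\frac{\sigma(\partial P)}{\mu(P)}.
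\end{equation*}
If $P=-P$, then $\cD_P$ vanishes on affine functions. A \emph{crease} is a function $\lambda^+=\max(\lambda,0)$, where $\lambda$ is an affine function whose zero set is a line meeting the interior of $P$.

\begin{theorem}[{Donaldson~\cite[Theorem~1 and the first remark after Corollary~1]{Don09}, \cite[Section~5]{Don02}}]\label{theorem:Donaldson}
Assume that $\cD_P$ vanishes on affine functions and is positive on all creases. Then $\cD_P(f)>0$ for every continuous convex function $f$ which is not affine, and Abreu's equation $\sum u^{ij}_{ij}=-a$ has a solution on $P$ with the Guillemin boundary conditions given by $\sigma$.
\end{theorem}

The polygon need not be Delzant. By Abreu~\cite{Abreu}, the solution is the symplectic potential of an orbifold cscK metric on the polarized toric surface of $P$. It is unique up to affine functions, since it minimizes Donaldson's functional and $-\log\det$ is strictly convex.

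We call a $\mathbb{Q}$-Gorenstein smoothing \emph{standard} if it is given by $xy=z^{n}+t$ at each point of type $A_{n-1}$, and by the $\mu_n$-quotient of this equation at each Wahl singularity of index $n$. Such smoothings are non degenerate in the sense of Biquard--Rollin.

\begin{theorem}[{Biquard--Rollin~\cite[Section~1.1]{BR}}]\label{theorem:BR}
Let $(X,L)$ be a polarized surface with Wahl and $A_n$ singularities, with no nonzero holomorphic vector fields, and with an orbifold cscK metric in $c_1(L)$. In a standard polarized smoothing, the fibers over small $t>0$ have cscK metrics in the class of the polarization. As $t\to0$, they converge to the orbifold metric away from the singular points.
\end{theorem}

\section{Antiflips over a singular del Pezzo surface}
\label{section:antiflips}

Let $e_1,e_2$ be the standard basis of $\mathbb{Z}^2$, let $e=\frac14(1,1)$, and put
\begin{equation*}
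N=\mathbb{Z}^2+\mathbb{Z}e,\qquad M=\{(x,y)\in\mathbb{Z}^2 : x+y\equiv0\bmod 4\}.
\end{equation*}
The rays $\pm e_1,\pm e_2$ define the toric surface $Z=(\mathbb{P}^1\times\mathbb{P}^1)/\mu_4$. It has two points of type $\frac14(1,1)$, given by the first and third quadrants, and two of type $A_3$. For $m\ge2$ set
\begin{equation}\label{equation:nu}
\nu_m=\tfrac14\bigl(m^2,(m+2)^2\bigr)=m^2e+(m+1)e_2=(m+2)^2e-(m+1)e_1.
\end{equation}
This vector is primitive, because $e,e_2$ is a basis of $N$. Let $W_m\to Z$ be obtained by adding the rays $\pm\nu_m$.

The fans are symmetric, so the inversion of the torus extends to an involution $\iota$ of $W_m$ and of $Z$. It exchanges opposite boundary orbits. Its fixed points are the four $2$-torsion points of the torus, where its derivative is $-1$.

\begin{definition}
We put $X_m=W_m/\iota$ and $Y=Z/\iota$, and we denote by $\pi\colon X_m\to Y$ the induced morphism. For a rational number $r>1$, we put
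\begin{equation*}
L_m=-K_{X_m}-(r-1)\pi^*K_Y.
\end{equation*}
\end{definition}

The map $\mathbb{P}^1\times\mathbb{P}^1\to Y$ has degree $8$ and is \'etale in codimension one. So $-K_Y$ is ample and $K_Y^2=1$. The singularities of $Y$ are one point $Q$ of type $\frac14(1,1)$, one $A_3$ and four $A_1$. In particular $2K_Y$ is Cartier.

\begin{lemma}\label{lemma:surface}
The morphism $\pi$ is as in Proposition~\ref{proposition:Mori}, and $X_m$ has the singularities listed in Theorem~\ref{maintheorem}. Moreover $-K_{X_m}$ is big, $H^i(\mathcal{O}_{X_m})=0$ for $i>0$, and $X_m$ has no nonzero holomorphic vector fields.
\end{lemma}

\begin{proof}
By \eqref{equation:nu}, we have
\begin{equation*}
e=\frac{(m+1)e_1+\nu_m}{(m+2)^2},\qquad e+e_2=\frac{(m^2-m-1)e_2+\nu_m}{m^2}.
\end{equation*}
So the cone $\langle e_1,\nu_m\rangle$ is resolved, starting from $e_1$, by $\frac{(m+2)^2}{m+1}=[m+4,2,\dotsc,2]$. The cone $\langle e_2,\nu_m\rangle$ is resolved, starting from $e_2$, by $\frac{m^2}{m^2-m-1}=[2,\dotsc,2,m+2]$. We obtain a resolution of $Q$ which is not minimal, so the curve of $\nu_m$ is a $(-1)$-curve. This gives \eqref{equation:chain} and the list of singularities.

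Bigness and the vanishing hold on the toric surface $W_m$, and they descend to $X_m$. A Demazure root of $W_m$ is an element $u\in M$ with value $-1$ on one ray and nonnegative values on the other five. These five contain two opposite pairs, which forces $u=0$. Hence there are no roots, and all vector fields on $W_m$ come from the torus; see Cox~\cite[Section~4]{Cox}. The involution acts on them by $-1$. A vector field on $X_m$ lifts to an invariant one on $W_m$, so it is zero.
\end{proof}

From now on $r$ is fixed and $(m+2)/m<r$. We take $d\mu=dx\,dy$ and put
\begin{equation*}
\alpha=\frac{2(m+2)}{m},\qquad\beta=\frac{2m}{m+2}.
\end{equation*}

\begin{lemma}\label{lemma:polygon}
The divisor $L_m$ is ample. The polygon of its pull-back to $W_m$ is the hexagon
\begin{equation*}
P_m=\Bigl\{(x,y)\in[-r,r]^2 : \Bigl|\frac x\alpha+\frac y\beta\Bigr|\le\frac r\alpha+\frac r\beta-1\Bigr\}.
\end{equation*}
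The measure $\sigma$ is the length on the four edges parallel to the axes, and each oblique edge has mass $\frac{8}{m(m+2)}$. We have $a=\frac{2}{r+1}$. For large $m$, the only linear automorphisms of $P_m$ are $\pm1$.
\end{lemma}

\begin{figure}[h]
\begin{tikzpicture}[scale=0.55]
\draw[dotted] (-3,-3) rectangle (3,3);
\draw[thick] (0,-3)--(3,-3)--(3,1.67)--(0,3)--(-3,3)--(-3,-1.67)--cycle;
\node at (-1.5,-3.4) {$\alpha$};
\node at (-3.4,-2.35) {$\beta$};
\node at (0,0) {$P_m$};
\end{tikzpicture}
\caption{The square $[-r,r]^2$ with two corners cut off.}
\end{figure}

\begin{proof}
The pull-back of $L_m$ has coefficient $r$ on the rays $\pm e_1,\pm e_2$, and coefficient $1+(r-1)(m^2+(m+2)^2)/4$ on $\pm\nu_m$. In the coordinates $x'=x+r$, $y'=y+r$, the inequality of $\nu_m$ is
\begin{equation*}
m^2x'+(m+2)^2y'\ge m^2+(m+2)^2-4=2m(m+2),
\end{equation*}
that is, $x'/\alpha+y'/\beta\ge1$. Since $\beta<\alpha<2r$, all six edges have positive length, so $L_m$ is ample.

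The triangle $\{x',y'\ge0,\ \langle\nu_m,(x',y')\rangle\le c\}$ has area $8c^2/(m(m+2))^2$. The derivative at $c=m(m+2)/2$ is the mass of the oblique edge, as claimed. We have $\alpha\beta=4$ and $\alpha+\beta=4+\frac{8}{m(m+2)}$. Hence $\mu(P_m)=4r^2-4$ and $\sigma(\partial P_m)=8r-8$, which gives $a$.

Up to sign, the edge vectors are $(2r-\alpha,0)$, $(0,2r-\beta)$ and $(\alpha,-\beta)$. The absolute values of their pairwise determinants are
\begin{equation*}
(2r-\alpha)(2r-\beta),\qquad(2r-\alpha)\beta,\qquad(2r-\beta)\alpha.
\end{equation*}
They are distinct if $r\ne\alpha,\beta$, which holds for large $m$. Then a linear automorphism of $P_m$ preserves each of the three vectors up to sign, so it is $\pm1$.
\end{proof}

\begin{proposition}\label{proposition:smoothing}
The polarized surface $(X_m,L_m)$ has a standard polarized smoothing $(\mathcal{X},\mathcal{L})\to\mathbb{D}$. For even $m$, its smooth fibers are of the form $(\mathrm{Bl}_p\Sigma,-rK_\Sigma-E)$. For odd $m$, they lie in one connected family of polarized surfaces which does not depend on $m$.
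\end{proposition}

\begin{proof}
Since $-K_{X_m}$ is big, there are no local-to-global obstructions to deform $X_m$, by Hacking--Prokhorov~\cite[Proposition~3.1]{HP}. So a standard smoothing $\mathcal{X}$ exists. Let $\Phi\colon\mathcal{X}\to\mathcal{Y}$ be its blow-down. As $H^1(\mathcal{O}_Y)=H^2(\mathcal{O}_Y)=0$, the line bundle $\mathcal{O}_Y(-2K_Y)$ extends uniquely to $\mathcal{Y}$ after shrinking $\mathbb{D}$. Call this extension $2\mathcal{A}$. Then
\begin{equation*}
\mathcal{L}=-K_{\mathcal{X}}+(r-1)\Phi^*\mathcal{A}
\end{equation*}
restricts to $L_m$, and it is relatively ample over a smaller disk.

Let $m$ be even. By Proposition~\ref{proposition:Mori}, $K_{\mathcal{Y}}$ is $\mathbb{Q}$-Cartier, so $\mathcal{A}=-K_{\mathcal{Y}}$. A general fiber $\Sigma$ of $\mathcal{Y}$ is a smooth del Pezzo surface with $K_\Sigma^2=1$, and the fiber of $\mathcal{X}$ is $\mathrm{Bl}_p\Sigma$. There $\mathcal{L}$ restricts to $-(K_\Sigma+E)-(r-1)K_\Sigma=-rK_\Sigma-E$.

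Let $m$ be odd. The flip $\mathcal{X}^+$ has the same smooth fibers as $\mathcal{X}$, and on them $\mathcal{L}$ agrees with $-K+(r-1)\mathcal{A}$. The central fiber $X^+$ is the minimal resolution of $Y$ at $Q$, which does not depend on $m$. It is also the quotient of a toric surface by $\iota$, and it has only Du Val singularities. So, as above, its semiuniversal deformation has a smooth base and all line bundles extend. In particular this family is projective and carries the class $-K+(r-1)\mathcal{A}$. By Nakai's criterion, the smooth fibers where this class is ample lie over the complement of countably many closed analytic subsets. This complement is connected, and the fibers of $\mathcal{X}^+$ for small $t\neq 0$ lie over it.
\end{proof}

The pairs $(\Sigma,p)$ form an irreducible family, and ampleness is Zariski open. Hence the even case also gives a single deformation class.

\begin{proposition}\label{proposition:Hilbert}
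If $r$ is an integer and $m$ is even, then $L_m$ is an integral Weil divisor, and for all $j\in\mathbb{Z}$
\begin{equation*}
\chi(X_m,\mathcal{O}(jL_m))=1+\tfrac12(r-1)j+\tfrac12(r^2-1)j^2.
\end{equation*}
\end{proposition}

\begin{proof}
If $\mathcal{E}$ is the exceptional divisor of $\Phi$, then $\Phi^*K_{\mathcal{Y}}=K_{\mathcal{X}}-\mathcal{E}$. So $\mathcal{L}$ is an integral $\mathbb{Q}$-Cartier divisor on the terminal $3$-fold $\mathcal{X}$. By Koll\'ar--Mori~\cite[Corollary~5.25]{KM}, the sheaf $\mathcal{O}(j\mathcal{L})$ is Cohen--Macaulay. Hence it is flat over $\mathbb{D}$ and restricts to $\mathcal{O}(jL_m)$. Now apply Riemann--Roch on a smooth fiber.
\end{proof}

\section{Constant scalar curvature along the Mori sequences}
\label{section:metrics}

As $m\to\infty$, the hexagons $P_m$ converge to
\begin{equation*}
P_\infty=\{(x,y)\in[-r,r]^2 : |x+y|\le2r-2\},
\end{equation*}
and the mass of the oblique edges tends to zero. Let $\cD_\infty$ be the limit of the functionals $\cD_{P_m}$. For $m\le\infty$, we write $\partial'P_m$ for the union of the four edges parallel to the axes. Thus
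\begin{equation*}
\cD_\infty(f)=\int_{\partial'P_\infty}f\,d\sigma-\frac{2}{r+1}\int_{P_\infty}f\,dx\,dy.
\end{equation*}
We use repeatedly that the mean of a convex function on a segment is at most the average of its two end values, with equality only if the function is affine there.

\begin{lemma}\label{lemma:limit}
We have $\cD_\infty(f)>0$ for every crease $f$ on $P_\infty$.
\end{lemma}

\begin{proof}
Put $w=(x+y)/2$ and $z=(x-y)/2$. Then $dx\,dy=2\,dw\,dz$ and
\begin{equation*}
P_\infty=\{|w|\le r-1,\ |z|\le r-|w|\}.
\end{equation*}
In these coordinates let $g(w)=f(w,r-|w|)+f(w,|w|-r)$. Then $\int_{\partial'P_\infty}f\,d\sigma=2\int g\,dw$, where $w$ runs over $[1-r,r-1]$. Integrating along the chords $w=\text{constant}$, we get
\begin{equation}\label{equation:first-bound}
\int_{P_\infty}f\,dw\,dz\le\int(r-|w|)\,g(w)\,dw.
\end{equation}

For a second bound, we cut $P_\infty$ into the rectangle $|z|\le1$ and two triangles. On the rectangle we have $f(w,z)+f(w,-z)\le g(w)$, so it contributes at most $\int g\,dw$. In the triangles we integrate along the chords $z=\pm(r-c)$, $|w|\le c$, for $0\le c\le r-1$. Their ends lie on $\partial'P_\infty$, and they contribute at most $\int|w|\,g(w)\,dw$. Hence
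\begin{equation}\label{equation:second-bound}
\int_{P_\infty}f\,dw\,dz\le\int(1+|w|)\,g(w)\,dw.
\end{equation}
The average of the two right-hand sides is $\frac{r+1}{2}\int g\,dw$. Therefore $\cD_\infty(f)\ge0$.

If the line of the crease is not of the form $w=\text{constant}$, then \eqref{equation:first-bound} is strict. Otherwise it crosses an open set of the chords in the triangles, and \eqref{equation:second-bound} is strict.
\end{proof}

Creases close to the boundary do not form a compact family, so we treat them separately. Put $\eta=\frac{r-1}{4r}$.

\begin{lemma}\label{lemma:boundary}
For all large $m$ the following holds. If $f\ge0$ is a nonzero continuous convex function on $P_m$ which vanishes on $(1-\eta)P_m$, then $\cD_{P_m}(f)>0$.
\end{lemma}

\begin{proof}
We divide $P_m$ into the six cones from the origin over its edges. Each edge in $\partial'P_m$ is at distance $r$ from the origin, and $f$ is nondecreasing along rays. So the four cones over these edges contribute at most $\eta r\int_{\partial'P_m}f\,d\sigma$ to $\int_{P_m}f$.

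Consider the lower oblique edge. We use the coordinates $x',y'$ of Lemma~\ref{lemma:polygon} and the function $h=x'/\alpha+y'/\beta$. In the cone over this edge, $f$ is supported in the strip
\begin{equation*}
1\le h\le h_0:=1+\eta\Bigl(\frac r\alpha+\frac r\beta-1\Bigr).
\end{equation*}
As $m\to\infty$, we have $\alpha\to2$ and $h_0\to1+\eta(r-1)<r$. So for large $m$, the chord at any level $h\le h_0$ in the strip has its ends $(\alpha h,0)$ and $(0,\beta h)$ on the two adjacent edges. The area between the levels $h$ and $h+dh$ is $\alpha\beta h\,dh$. Hence the integral of $f$ over the strip is at most
\begin{equation*}
\frac{\alpha\beta h_0}{2}\int_1^{h_0}\bigl(f(\alpha h,0)+f(0,\beta h)\bigr)\,dh.
\end{equation*}
Since $\beta<\alpha$, this is at most $\alpha h_0/2$ times the integral of $f$ over the two adjacent edges. The upper oblique edge uses the other two edges of $\partial'P_m$. Altogether
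\begin{equation*}
a\int_{P_m}f\,d\mu\le\frac{2}{r+1}\Bigl(\eta r+\frac{\alpha h_0}{2}\Bigr)\int_{\partial'P_m}f\,d\sigma.
\end{equation*}
The coefficient on the right tends to $\frac{2}{r+1}(1+\eta(2r-1))$, which is less than $1$. Finally $f$ is positive at some vertex, and every vertex lies on $\partial'P_m$. So the integral on the right is positive, and the assertion follows.
\end{proof}

\begin{proposition}\label{proposition:positivity}
For all large $m$, we have $\cD_{P_m}(f)>0$ for every continuous convex function $f$ on $P_m$ which is not affine.
\end{proposition}

\begin{proof}
By Theorem~\ref{theorem:Donaldson}, it suffices to consider creases. Suppose that $\cD_{P_m}(\lambda_m^+)\le0$ for infinitely many $m$. We may assume that $\lambda_m$ has a gradient of length one. Since $\lambda^+-(-\lambda)^+$ is affine, we may also assume that $\lambda_m(0)\le0$. By Lemma~\ref{lemma:boundary}, the line $\lambda_m=0$ meets $(1-\eta)P_m$ for large $m$. Then a subsequence converges to an affine function $\lambda$ whose zero line meets $(1-\eta)P_\infty$, and $\cD_\infty(\lambda^+)\le0$. This contradicts Lemma~\ref{lemma:limit}.
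\end{proof}

\begin{theorem}\label{theorem:metrics}
For all large $m$, the class $c_1(L_m)$ contains an orbifold cscK metric. The fibers over small $t>0$ of the smoothing in Proposition~\ref{proposition:smoothing} have cscK metrics in $c_1(\mathcal{L}_t)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{proposition:positivity} and Theorem~\ref{theorem:Donaldson}, Abreu's equation has a solution $u$ on $P_m$. The function $u(-x,-y)$ is also a solution, so it differs from $u$ by a linear function. Subtracting a suitable linear function, we may assume that $u$ is even. Then its Legendre transform, which is a K\"ahler potential on the torus, is invariant under $\iota$. So the metric descends from $W_m$ to $X_m$. The second assertion follows from Lemma~\ref{lemma:surface} and Theorem~\ref{theorem:BR}.
\end{proof}

\section{K-stability of the limits}
\label{section:stability}

We now prove that $(X_m,L_m)$ is K-stable. Since $X_m$ is singular and not toric, we give a direct argument which covers all test configurations.

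Let $(W,H)$ be $W_m$ with a multiple of the pull-back of $L_m$, chosen so that its polygon $P$ is a lattice polygon. In this section $\mu$ is normalized so that $M$ has covolume one. These rescalings do not affect Proposition~\ref{proposition:positivity}. The space $R_k=H^0(W,kH)$ has a basis of characters $\chi^u$ with $u\in kP\cap M$, and $\iota$ acts by $\chi^u\mapsto\chi^{-u}$.

Fix an ample test configuration of $(W,H)$, with filtration $F$. By an \emph{order} we mean a total order $\prec$ on $M$ which is invariant under translations. For $0\ne s\in R_k$, let $\ini_\prec(s)$ be the least exponent occurring in $s$. A subspace $V\subset R_k$ has exactly $\dim V$ initial exponents. Put
\begin{equation*}
g_k(u)=\max\{\lambda : u\in\ini_\prec(F^\lambda R_k)\}\qquad(u\in kP\cap M).
\end{equation*}
The values of $g_k$ are the jumping numbers of $F$ on $R_k$, with multiplicities. As $F$ is multiplicative, we have $g_{k+l}(u+v)\ge g_k(u)+g_l(v)$.

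\begin{lemma}[cf.~Boucksom--Chen~\cite{BC}, Witt Nystr\"om~\cite{WN}]\label{lemma:transform}
There is a continuous concave function $G_\prec$ on $P$ such that $g_k(u)\le kG_\prec(u/k)$ for all $k$ and $u$, and such that $g_k(u_k)/k\to G_\prec(x)$ whenever $u_k/k$ tends to an interior point $x$.
\end{lemma}

\begin{proof}
On the interior this is the Fekete lemma for superadditive functions \cite[Section~3]{WN}. The function $G_\prec$ is bounded there. Its upper semicontinuous extension to $P$ is concave, and it is continuous because $P$ is a polygon. For $u\in\partial(kP)$, the point $ju/(jk+1)$ is interior, and
\begin{equation*}
(jk+1)\,G_\prec\Bigl(\frac{ju}{jk+1}\Bigr)\ge g_{jk+1}(ju)\ge jg_k(u)+g_1(0).
\end{equation*}
Divide by $j$ and let $j\to\infty$.
\end{proof}

By dominated convergence, the pairs $(u/k,g_k(u)/k)$ become distributed as $(x,G_\prec(x))$ with $x$ uniform in $P$. In particular the distribution of $G_\prec$ is the Duistermaat--Heckman measure, for every order, and its mean is $F_0$.

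\begin{lemma}\label{lemma:DF}
For every order, we have $\DF\ge\cD_P(-G_\prec)/\mu(P)$.
\end{lemma}

\begin{proof}
Write $G=G_\prec$. Triangulate $P$ by lattice triangles of area $\frac12$, and divide each of them into $k^2$ congruent triangles in the usual way. Let $d(u)$ be the number of small triangles containing the point $u/k$. Except at the vertices of the first triangulation, $d(u)=6$ in the interior and $d(u)=3$ on the boundary. The concave function $G$ lies above its piecewise linear interpolation, so
\begin{equation*}
k^2\int_PG\,d\mu\ge\sum_u\frac{d(u)}{6}G(u/k)=\sum_uG(u/k)-\frac k2\int_{\partial P}G\,d\sigma+o(k).
\end{equation*}
By Lemma~\ref{lemma:transform},
\begin{equation*}
w(k)=\sum_ug_k(u)\le k^3\int_PG\,d\mu+\frac{k^2}{2}\int_{\partial P}G\,d\sigma+o(k^2).
\end{equation*}
Also $\dim R_k=k^2\mu(P)+\frac k2\sigma(\partial P)+1$. We divide, and use that $F_0$ is the mean of $G$. This gives $F_1\le\cD_P(G)/(2\mu(P))$.
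\end{proof}

The next lemma handles the case of equality. It is where we use that $P$ has no reflection symmetry.

\begin{lemma}\label{lemma:equality}
Assume that the only linear automorphisms of $P$ are $\pm1$ and that $F$ is $\iota$-invariant. If $G_\prec$ is affine for every order, then it is constant.
\end{lemma}

\begin{proof}
Write $G_\prec=F_0+\ell_\prec$ with $\ell_\prec\in N_{\mathbb{R}}$, and let $B$ be the set of all $\ell_\prec$. Its elements have the same distribution on $P$. Suppose that they are nonzero. Give $N_{\mathbb{R}}$ the inner product $(\xi,\ell)=\int_P\xi\ell\,d\mu$. The elements of $B$ have the same norm and the same maximum on $P$. So they lie on an ellipse and on the boundary of a polygon, and $B$ is finite. Since $F$ is $\iota$-invariant, reversing the order replaces $G_\prec(x)$ by $G_\prec(-x)$. Hence $B=-B$, and the convex hull of $B$ has an edge. Thus there is $\xi\ne0$ such that $(\xi,\cdot)$ attains its minimum on $B$ at two distinct elements $\ell$ and $\ell'$.

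Choose an order $\prec_0$ with $u\prec_0v$ whenever $\xi(u)<\xi(v)$, and put $\ell_0=\ell_{\prec_0}$. For a subspace $V\subset R_k$, let $V_c$ consist of the elements of $V$ all of whose exponents satisfy $\xi\ge c$. For any order,
\begin{equation*}
\#\{u\in\ini_\prec(V):\xi(u)\ge c\}\ge\dim V_c,
\end{equation*}
and equality holds for $\prec_0$. Apply this to the spaces $F^\lambda R_k$ and let $k\to\infty$. We obtain
\begin{equation}\label{equation:domination}
\mu\{\ell_\prec\ge b,\ \xi\ge c\}\ge\mu\{\ell_0\ge b,\ \xi\ge c\}\qquad(b,c\in\mathbb{R}).
\end{equation}
As $\ell_\prec$ and $\ell_0$ have the same distribution, the integral over $\mathbb{R}^2$ of the difference of the two sides is $(\xi,\ell_\prec)-(\xi,\ell_0)$. Since $\ell_0\in B$, minimality forces equality in \eqref{equation:domination} when $\ell_\prec$ is $\ell$ or $\ell'$.

So the pairs $(\xi,\ell)$ and $(\xi,\ell')$ of functions on $P$ have the same joint distribution. Therefore $\ell-\ell'$ has mean zero on every chord $P\cap\{\xi=c\}$, that is, it vanishes at the midpoint. The nonzero function $\ell-\ell'$ is orthogonal to $\xi$. Hence there is a linear reflection which preserves $\xi$ and changes the sign of $\ell-\ell'$. It preserves every chord, so it preserves $P$. This is a contradiction.
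\end{proof}

\begin{theorem}\label{theorem:K-stable}
For all large $m$, the polarized surface $(X_m,L_m)$ is K-stable.
\end{theorem}

\begin{proof}
Let $\mathcal{T}$ be a nontrivial normal ample test configuration of $(X_m,L_m)$. Let $\mathcal{W}$ be its normalization in the function field of $W_m\times\mathbb{A}^1$, with the pulled back polarization. This is a normal ample test configuration of $W_m$, with an action of $\iota$. Outside the central fiber, the map $\mathcal{W}\to\mathcal{T}$ is \'etale in codimension one. So $K_{\mathcal{T}}+\mathcal{T}_{0,\mathrm{red}}$ pulls back to $K_{\mathcal{W}}+\mathcal{W}_{0,\mathrm{red}}$, and \eqref{equation:Mabuchi} gives $\MNA(\mathcal{T})=\MNA(\mathcal{W})$. Let $\mathcal{W}_d$ be a normalized base change of degree $d$ with reduced central fiber. Then
\begin{equation*}
\DF(\mathcal{T})\ge\MNA(\mathcal{T})=\tfrac1d\DF(\mathcal{W}_d).
\end{equation*}

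The quotient $\mathcal{W}_d/\iota$ is the normalized base change of $\mathcal{T}$, which is nontrivial. So $\mathcal{W}_d$ is nontrivial, and its Duistermaat--Heckman measure is not a Dirac mass. Its filtration is $\iota$-invariant. By Lemmas~\ref{lemma:polygon} and~\ref{lemma:equality}, there is an order for which $G_\prec$ is not affine. By Lemma~\ref{lemma:DF} and Proposition~\ref{proposition:positivity}, we get $\DF(\mathcal{W}_d)>0$.
\end{proof}

Together with Lemma~\ref{lemma:surface}, Proposition~\ref{proposition:smoothing} and Theorem~\ref{theorem:metrics}, this proves Theorem~\ref{maintheorem}.

\section{Unboundedness and collapsing}
\label{section:unbounded}

\begin{proof}[Proof of Corollary~\ref{maincorollary-unbounded}]
Take $m$ even and large. By Theorem~\ref{maintheorem}, $(X_m,L_m)$ is K-stable, and it is the central fiber of a family of surfaces $(\mathrm{Bl}_p\Sigma,-rK_\Sigma-E)$ which are cscK for small $t>0$. The choice of the ray is free, since replacing $t$ by $e^{i\theta}t$ keeps the smoothing standard. So the cscK fibers accumulate at $X_m$ from every direction. The surfaces $\mathrm{Bl}_p\Sigma$ have no vector fields, so the cscK ones are K-stable by Stoppa~\cite{Stoppa}.

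Moreover, all fibers over a small punctured disk may be assumed cscK. Indeed, the cscK condition is open in this family by LeBrun--Simanca~\cite{LS}. If $t_0$ is a cscK parameter, then so is a neighborhood of $t_0$, and the estimates of \cite{BR} for a polarized smoothing do not depend on the ray; see \cite[Sections~1.1 and~2.3]{BR}.

The singularity $[m+4,2,\dotsc,2]$ of $X_m$ is rational of multiplicity $m+4$, so its embedding dimension is $m+5$. But the embedding dimensions of the fibers of a morphism of finite type are bounded. Hence the $X_m$ are unbounded. Finally, a good moduli space morphism is quasi-compact. If its target were of finite type, the stack would be of finite type too, and the family over an atlas would bound the $X_m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincorollary-collapse}]
Let $m$ be even and large, and let $o\in X_m$ be the point whose orbifold group has order $(m+2)^2$. Let $v$ be the volume of the unit ball of $\mathbb{R}^4$. For small $\rho$, the ball $B(o,3\rho)$ of the orbifold cscK metric has volume less than $82v\rho^4/(m+2)^2$. Fix such a $\rho<1$ and a point $x$ at distance $\rho$ from $o$.

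We identify compact subsets of the smooth locus of $X_m$ with subsets of the nearby fibers. Let $U_t$ be the region in the fiber over $t$ which corresponds to $B(o,3\rho)$. The total volume does not depend on $t$, and the metrics converge away from the singular points by Theorem~\ref{theorem:BR}. So $\limsup_{t\to0}\Vol(U_t)\le\Vol B(o,3\rho)$. A path from $x$ which leaves $U_t$ crosses the annulus between the radii $\rho$ and $3\rho$, so it is longer than $\rho$ for small $t$. Therefore the ball of radius $\rho$ about $x$ lies in $U_t$, and
\begin{equation*}
\frac{\Vol B(x,\rho)}{\rho^4}<\frac{82v}{(m+2)^2}
\end{equation*}
for small $t>0$. Now let $m\to\infty$. A uniform Sobolev inequality would bound these ratios from below; see Hebey~\cite[Lemma~2.2]{Hebey}. The last assertion follows from $c_1^2=0$, $c_1\cdot L=r-1$ and $L^2=r^2-1$, by taking $r$ close to $1$.
\end{proof}

\begin{remark}
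Taking products with a fixed polarized cscK manifold, one obtains unbounded sets of cscK orbifold limits of one family in every dimension at least two.
\end{remark}

\begin{remark}
As for canonically polarized and Fano varieties, the polarization of a limit is only $\mathbb{Q}$-Cartier. Here no fixed multiple is Cartier on all limits, because the exceptional curve of $\pi$ has degree $\frac{2}{m(m+2)}$ with respect to $L_m$. Our surfaces have $c_1^2=0$, so they lie outside the controlled cone and do not decide \cite[Problem~8.5]{ZZ}. We do not know whether unbounded K-stable limits occur for some polarization of a smooth del Pezzo surface.
\end{remark}

\end{document}
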